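\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{statement}[theorem]{Statement}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\CC{\mathbb C}\def\FF{\mathbb F}\def\LL{\mathbb L}
\def\cO{\mathcal O}\def\cK{\mathcal K}\def\cA{\mathcal A}\def\cG{\mathcal G}\def\cR{\mathcal R}
\def\ve{\varepsilon}\def\one{\mathbf 1}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
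\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The Gouv\^ea--Mazur conjecture for almost all slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gouv\^ea and Mazur predicted that the multiplicity of a slope $\alpha$ in $S_k(\Gamma_0(Np))$ depends only on $k$ modulo $(p-1)p^m$ once $m\geq\alpha$. This has counterexamples. For $p\geq5$ and squarefree $N$, we prove that it nevertheless holds in all weights for almost all $\alpha$: the large exceptional slopes up to $X$ lie in $O(\log^*X)$ intervals of bounded multiplicative length. In fact $m\geq(\frac{p-1}{p+1}+o(1))\alpha$ suffices, and the constant is optimal. The same holds at any level after localizing at any residual representation that is not of supersingular CM type, whether or not it is reducible at $p$.
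\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and an integer $N\geq1$ prime to $p$, and let $v$ be the valuation of $\CC_p$ with $v(p)=1$. For a $U_p$-stable space $S$ of modular forms, let $d(S,\alpha)$ be the number of eigenvalues of $U_p$ on $S$ of valuation $\alpha$, counted with multiplicity. Put $S_k:=S_k(\Gamma_0(Np))$. The problem is to find the least $M(\alpha)$ for which the following holds.

\begin{statement}\label{state}
If $k_1,k_2\geq2\alpha+2$ and $k_1\equiv k_2\pmod{(p-1)p^m}$ for an integer $m\geq M(\alpha)$, then $d(S_{k_1},\alpha)=d(S_{k_2},\alpha)$.
\end{statement}

\begin{conjecture}[Gouv\^ea--Mazur \cite{GM}]\label{conj}
One may take $M(\alpha)=\alpha$.
\end{conjecture}

Coleman \cite{Co} showed that some $M(\alpha)$ exists, and Wan \cite{Wan} obtained $M(\alpha)=O(\alpha^2)$. Buzzard and Calegari \cite{BC} found a counterexample to Conjecture~\ref{conj} with $p=59$ and $N=1$, which left the question of a linear bound.

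The space $S_k$ is the direct sum of its localizations $S_{k,\bar r}$, where $\bar r$ runs over the finitely many semisimple residual representations of cuspidal eigenforms of level $\Gamma_0(N)$. Ren \cite{Ren} proved a bound $\alpha+O(1)$ for $S_{k,\bar r}$ when $p\geq11$, $\bar r$ is irreducible, and $\bar r|_{\Gal_{\QQ_p}}$ is reducible and generic. That proof rests on the ghost conjecture of Bergdall and Pollack \cite{BP}, established in this case by Liu, Truong, Xiao and Zhao \cite{L1,L2}; see \cite{Wang} for a non-generic case. The ghost conjecture does not apply when $\bar r|_{\Gal_{\QQ_p}}$ is irreducible, which is the situation of the counterexample.

In this paper we treat the locally reducible and irreducible cases together, and find the true size of $M(\alpha)$ outside a very sparse set of slopes. Say that $\bar r$ is \emph{of supersingular CM type} if $\bar r|_{\Gal_{\QQ_p}}$ is irreducible and $\bar r$ is induced from an imaginary quadratic field in which $p$ is inert. For a finite set $E\subset\ZZ_p$ put
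\[
\delta_E(k_1,\alpha):=\max\big\{\min\{v(k_1-e),v(k-e)\}\;:\;e\in E,\ k\in\ZZ\cap[\alpha/3,\,3p\alpha]\big\},
\]
the empty maximum being $0$.

\begin{theorem}[Main theorem]\label{main}
Let $p\geq5$. For each $\bar r$ there is a constant $c$ with the following properties.
\begin{enumerate}
\item Suppose that $\bar r$ is not of supersingular CM type. There is a finite set $E\subset\ZZ_p$, empty if $\bar r|_{\Gal_{\QQ_p}}$ is reducible, such that
$d(S_{k_1,\bar r},\alpha)=d(S_{k_2,\bar r},\alpha)$ whenever $\alpha\geq c$, $k_1,k_2>\alpha+1$, and $k_1\equiv k_2\pmod{(p-1)p^m}$ with
\[
m\geq\frac{p-1}{p+1}\,\alpha+c\,(\log\alpha)^2\big(\log\alpha+\delta_E(k_1,\alpha)\big).
\]
\item Let $\bar r$ be arbitrary. If $k=2\alpha+2$ is large, $S_{k,\bar r}\neq0$, and $m=\lfloor\frac{p-1}{p+1}\alpha-c\log\alpha\rfloor$, then
$d(S_{k,\bar r},\alpha)\neq d(S_{k+(p-1)p^m,\bar r},\alpha)$.
\end{enumerate}
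\end{theorem}

The term $\delta_E$ matters only when one of finitely many fixed $p$-adic numbers has a Liouville-type approximation by an integer of size about $\alpha$. For any $p$-adic number such approximations are extremely rare. Moreover, no $\bar r$ of squarefree level is of supersingular CM type. We thus get a result on the original, unlocalized conjecture. Here $\log^*$ is the iterated logarithm.

\begin{corollary}\label{cor}
Let $p\geq5$ and let $N$ be squarefree. Let $E$ be the union of the sets in Theorem~\ref{main}(1).
\begin{enumerate}
\item There is a set $Z$ of positive integers, with $O(\log^*X)$ elements up to $X$, such that Statement~\ref{state} holds with
\[
M(\alpha)=\tfrac{p-1}{p+1}\,\alpha+O(\sqrt\alpha\,\log^2\alpha)
\]
for all large $\alpha\notin\bigcup_{k\in Z}[\frac k{3p},3k]$. In particular, Conjecture~\ref{conj} is true for these slopes, in all weights. The constant $\frac{p-1}{p+1}$ cannot be lowered.
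\item Given a neighbourhood of $E$ in $\ZZ_p$, Conjecture~\ref{conj} is true for all large $\alpha$ and all $k_1$ outside this neighbourhood.
\item If $v(k-e)=o(k/\log^2k)$ as $k\to+\infty$ for each $e\in E$, then Conjecture~\ref{conj} is true for all large $\alpha$.
\end{enumerate}
\end{corollary}

Theorem~\ref{main}(1) follows from two results. The main technical one is Theorem~\ref{tech}. It holds for every $\bar r$ and bounds the modulus in terms of the amount by which $v(a_p)$ exceeds Gouv\^ea's threshold $\frac{k-1}{p+1}$ \cite{Go} in weights $k$ of size about $\alpha$. Proposition~\ref{excess} then controls this excess, using a finiteness theorem of Calegari and Talebizadeh Sardari \cite{CS}.

The Newton polygon is in general not the ghost polygon. We show that it still has explicit supporting lines at logarithmically spaced slopes (\S\ref{s4}). We then follow these lines, by a maximum principle for the resolvent of $U_p$, as the weight approaches a small classical weight (\S\ref{s3}). The rank estimate in \S\ref{s4} is a form of the corank theorem of \cite{L2}, the exponents it produces are those of \cite{BP}, and the accompanying degree bound is a version of the halo estimate of \cite{LWX}.

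\begin{remark}
We do not prove a linear bound for \emph{every} slope. The set $E$ is not effective, and we cannot rule out that it contains a $p$-adic Liouville number. For the remaining slopes, and for $\bar r$ of supersingular CM type, Theorem~\ref{tech} gives only $O(\alpha\log^2\alpha)$. The primes $2$ and $3$ are not treated.
\end{remark}

\section{The characteristic power series}\label{s2}

In this section we set up the $U_p$-operator, state the two results just mentioned, and deduce Theorem~\ref{main}(1) from them. Throughout, $p\geq5$ and $\bar r:\Gal_\QQ\to\GL_2(\FF)$ is fixed, and $\cO:=W(\FF)$. \emph{From now on the letter $k$ refers to the weight $k+2$.} Write $\det\bar r=\omega^{k_0+1}$; the integer $k_0$ is even. Put
\[
\cK:=\{k\geq0:\ k\equiv k_0 \bmod (p-1)\}.
\]

\begin{notation}
Let $K:=\GL_2(\ZZ_p)$, let $I$ be the upper Iwahori subgroup, and let $T\subset I$ be the group of diagonal Teichm\"uller matrices. Put $\Pi:=\mat01p0$ and $w_l:=\mat011l$ for $0\leq l<p$. Then $K=I\sqcup\bigsqcup_lIw_l$ and $w_l\Pi=\mat p0{lp}1$.

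For $\kappa\in\cO_{\CC_p}$, let $\cA_\kappa$ be the Banach space with orthonormal basis $\zeta^j$, $j\geq0$, where $\zeta:=p^{1/2}z$. A matrix $\gamma=\mat{\gamma_1}{\gamma_2}{\gamma_3}{\gamma_4}\in M_2(\ZZ_p)$ with $p\mid\gamma_3$ and $p\nmid\gamma_4$ acts by
\[
(f|\gamma)(z)=\omega(\gamma_4)^{k_0}\Big(\frac{\gamma_3z+\gamma_4}{\omega(\gamma_4)}\Big)^{\kappa}f\Big(\frac{\gamma_1z+\gamma_2}{\gamma_3z+\gamma_4}\Big),
\]
where $\omega$ also denotes the Teichm\"uller character. As $v(m!)\leq(m-1)/4$ for $m\geq1$, the group $I$ acts by isometries that are diagonal modulo $p^{1/2}$. For $\kappa=k\in\cK$, the polynomials of degree $\leq k$ form the representation $\Sym^k$ of $\GL_2(\QQ_p)$, and $z^j|\Pi=(pz)^{k-j}$.
\end{notation}

\begin{definition}
A \emph{pair} is a finitely generated projective right $\cO[\![K]\!]$-module $P$ with a continuous $\cO$-linear bijection $\iota:P\to P$ such that $\iota(g\gamma)=\iota(g)\Pi\gamma\Pi^{-1}$ for $\gamma\in I$. On $\mathcal S_P:=\Hom_I(P,\cA_\kappa)$, with the sup norm, define $U=U(\kappa)$ by
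\[
(U\phi)(g):=\sum_{l=0}^{p-1}\phi\big(\iota(g)w_l^{-1}\big)\big|w_l\Pi .
\]
\end{definition}

This weakens the notion of projective augmented module in \cite{L1}: nothing is assumed about $\iota^2$.

Over $I$, the module $P$ is a direct sum of modules $\chi\otimes_{\cO[T]}\cO[\![I]\!]$, each generated by a $T$-eigenvector $g$. So $\mathcal S_P$ has an orthonormal basis indexed by the $(g,j)$ such that $z^j$ and $g$ have the same $T$-character. The vector $(g,j)$ sends $g$ to $\zeta^j$ and the other generators to $0$; we call $j$ its \emph{degree}. The number of basis vectors of degree $<d$ is
\[
n_d=n_d(P)=\theta(P)\,d+O(1)
\]
for a constant $\theta(P)$. An entry of $U$ with row degree $i$ and column degree $j$ is analytic in $\kappa$, and
\begin{equation}\label{entry}
v(U_{ij})\geq\frac{i+j}2+\min_{m\leq i}v\binom\kappa m\geq\frac i4+\frac j2,
\end{equation}
because the matrices in $Iw_l\Pi$ have first column divisible by $p$. Thus $U$ is compact, and $C_P(\kappa,t):=\det(1-tU)$ is entire in $t$, uniformly in $\kappa$.

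For $k\in\cK$ put $a_k(P):=\dim\Hom_K(P,\Sym^k)$ and $b_k(P):=n_{k+1}(P)$. The \emph{classical subspace} $\Hom_I(P,\Sym^k)$ has dimension $b_k(P)$. On it define
\[
(\Tr\phi)(g):=\phi(g)+\sum_l\phi(gw_l^{-1})|w_l,\qquad (W\phi)(g):=\phi(\iota g)|\Pi .
\]
Then $\Tr/(p+1)$ is a projector of rank $a_k(P)$, the map $p^{-k/2}W$ is an isometry, and
\begin{equation}\label{cl}
U=W(\Tr-1),\qquad U^{-1}=(p^{-1}\Tr-1)W^{-1}.
\end{equation}

\begin{definition}
For $k\in\cK$, the \emph{excess} $\ex(k)$ is the least number $\geq0$ such that
$\min\{v(a_p(f)),\frac{k+1}2\}\leq\frac{k+1}{p+1}+\ex(k)$
for all eigenforms $f\in S_{k+2}(\Gamma_0(N))$ with residual representation $\bar r$.
\end{definition}

\begin{lemma}\label{global}
There are pairs $P_0,P_1$ with $\theta(P_1)>\theta(P_0)$ such that $C:=C_{P_1}/C_{P_0}$ is entire in $t$, uniformly in $\kappa$, and the following holds. Let $0<k\in\cK$, $a:=a_k(P_1)-a_k(P_0)$ and $b:=b_k(P_1)-b_k(P_0)$.
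\begin{enumerate}
\item A slope $\alpha\in(0,k+1)$ has multiplicity $2d(S_{k+2,\bar r},\alpha)$ in $C(k,t)$.
\item The series $C(k,t)$ has at least $a$ slopes $\leq\frac{k+1}{p+1}+\ex(k)$, at most $b-a$ slopes $<\frac{p(k+1)}{p+1}-\ex(k)$, and at least $b-2a$ slopes equal to $k/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma=\Gamma_0(N)$ acts on a tree with stabilizers of order prime to $p$. So the completed homology complex $\mathcal C=\cO\otimes^{\mathbf L}_{\cO[\Gamma]}\cO[\![K]\!]$ is a two-term complex of finitely generated projective modules. The complex $\Hom_K(\mathcal C,V)$ computes $H^*(\Gamma,V)$, and since $\Gamma I=K$, the complex $\Hom_I(\mathcal C,V)$ computes $H^*(\Gamma_0(Np),V)$. The Hecke operators away from $Np$ act on $\mathcal C$ up to homotopy, and the localization at $\bar r$ is a direct summand (cf.\ \cite[\S2]{GN}). We represent it by a two-term complex $P_1\to P_0$.

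The Atkin--Lehner operator at $p$ gives a homotopy equivalence between the restriction of this complex to $I$ and its twist by $\Pi$. The terms of these two complexes are isomorphic. Indeed, the multiplicity of $\chi$ in $P_i|_I$ is the rank of $\Hom_K(P_i,\mathrm{Ind}_I^K\chi)$, and $\chi$ and its Weyl conjugate have isomorphic inductions in characteristic $0$. Each complex is the sum of a minimal and a contractible one, and a homotopy equivalence of minimal complexes is an isomorphism. By Krull--Schmidt, our equivalence is homotopic to an isomorphism of complexes $\iota$. This makes $P_0$ and $P_1$ into pairs, and $U$ into a chain map inducing $U_p$.

For $\kappa\neq0$ we have $H^0(\Gamma_0(Np),\cA_\kappa)=0$: invariance under $\mat1101$ forces a function to be constant, and $\mat10{Np}1$ fixes no nonzero constant. So $\mathcal S_{P_0}$ injects into $\mathcal S_{P_1}$. Hence $C(\kappa,t)$ is entire and its slopes are among those of $C_{P_1}(\kappa,t)$. This gives the uniformity, and $\kappa=0$ follows by continuity.

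By \eqref{entry}, the slopes $<k+1$ of $C(k,t)$ are those of $U_p$ on the $b$-dimensional space $H^1(\Gamma_0(Np),\Sym^k)_{\bar r}$. By Eichler--Shimura this space consists of two copies of $S_{k+2,\bar r}$ and of Eisenstein series, which have slopes $0$ and $k+1$. Its $p$-new part has dimension $b-2a$ and slope $k/2$. Its $p$-old part gives $a$ pairs of slopes $\lambda,\,k+1-\lambda$ with $\lambda=\min\{v(a_p),\frac{k+1}2\}$. This proves (1) and (2).

Finally, if $f$ is a mod $p$ eigenform for $\bar r$, then the $f(q^{p^j})$ are linearly independent mod $p$ forms with the same eigenvalues away from $Np$. Multiplying by powers of the Hasse invariant shows that $a$, hence $b$, is unbounded in $k$. So $\theta(P_1)>\theta(P_0)$.
\end{proof}

Write $C=\sum c_n(\kappa)t^n$ and put
\[
F(\kappa,s):=\min_n\big(v(c_n(\kappa))-ns\big)=-\sum_\lambda\max\{s-\lambda,0\},
\]
where $\lambda$ runs over the slopes of $C(\kappa,t)$. Define $F_P$ from $C_P$ in the same way, so that $F=F_{P_1}-F_{P_0}$. Implied constants depend only on $p$, $N$, $\bar r$ and the pair under discussion. The next two results are proved in \S\ref{s3} and \S\ref{s5}.

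\begin{theorem}\label{tech}
For every $\bar r$ there is a constant $c$ such that, for all $\kappa_0\in\ZZ_p$ and $s\geq c$, the function $F(\,\cdot\,,s)$ is constant on the disc
\[
v(\kappa-\kappa_0)\geq\frac{p-1}{p+1}\,s+c\,(\log s)^2\Big(\log s+\max_k\min\{v(\kappa_0-k),\ex(k)\}\Big),
\]
where $k$ runs over $\cK\cap[s/2,\,2(p+1)s]$.
\end{theorem}

\begin{proposition}\label{excess}
If $\bar r$ is not of supersingular CM type, there is a nonzero $\Phi\in\cO[Y]$ with $\ex(k)\leq v(\Phi(k))$ for all $k\in\cK$. If $\bar r|_{\Gal_{\QQ_p}}$ is reducible, $\Phi$ can be taken constant.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}(1) assuming these results]
Let $E$ be the set of $e\in\ZZ_p$ with $\Phi(e-2)=0$. The other roots of $\Phi$ are at positive distance from $\ZZ_p$, so $\ex(k)=O(1+\max_{e\in E}v(k+2-e))$. We may assume that $\kappa_0:=k_1-2$ lies in $\cK$, since otherwise both spaces vanish. For $|s-\alpha|\leq1$, the maximum in Theorem~\ref{tech} is $O(1+\delta_E(k_1,\alpha))$ by the ultrametric inequality. Hence $F(k_1-2,s)=F(k_2-2,s)$ for these $s$. The multiplicity of $\alpha$ is the drop of $\partial F/\partial s$ at $\alpha$, so Lemma~\ref{global}(1) applies.
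\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor} assuming Theorem~\ref{main}]
A quadratic field in which $p$ is inert ramifies at a prime $q\neq p$. If $\bar r$ is induced from it, some element of inertia at $q$ has trace $0$. For squarefree $N$ such elements are unipotent, so no $\bar r$ is of supersingular CM type. Parts (2) and (3) follow at once.

For (1), let $Z$ be the set of $k\geq1$ with $v(k-e)\geq\sqrt k$ for some $e\in E$. If $k<k'$ belong to the same $e$, then $k'-k\geq p^{\sqrt k}$, which gives the count. Outside the stated intervals, $\delta_E(k_1,\alpha)\leq\sqrt{3p\alpha}$ for all $k_1$. The optimality is Theorem~\ref{main}(2).
\end{proof}

\section{Supporting lines and near-Steinberg weights}\label{s3}

By continuity it suffices to consider rational $s$ and rational radii. We write $p^s$ for any element of $\CC_p$ of valuation $s$. Let $\LL$ be the completion of $\CC_p(\tau)$ for the Gauss norm. Then $F(\kappa,s)$ is the valuation of $C(\kappa,\tau p^{-s})\in\LL$. The lowest and highest powers of $\tau$ attaining this valuation count the slopes $<s$ and $\leq s$ respectively.

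\begin{lemma}\label{basic}
\begin{enumerate}
\item If $F(\kappa,s)\geq F(\kappa_0,s)-e$ for $v(\kappa-\kappa_0)\geq\rho$, then $F(\,\cdot\,,s)$ is constant for $v(\kappa-\kappa_0)>\rho+e$. The same holds for $F_P$.
\item The minimum of $F(\kappa_0+x,s)$ over $v(x)\geq\rho$ is attained with $v(x)=\rho$, and is a concave function of $(\rho,s)$. The same holds for $F_P$.
\item If $F_{P_1}(\,\cdot\,,s)$ is constant on a closed disc, so is $F(\,\cdot\,,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $C(\kappa_0+x,t)=\sum c_{n,m}t^nx^m$. The minimum in (2) is the Gauss valuation $\min(v(c_{n,m})+m\rho-ns)$, attained outside finitely many residue discs. This gives (2). In (1), it shows that the term with $m=0$ dominates on the smaller disc. Part (3) follows from $F_{P_1}=F+F_{P_0}$ and the additivity of Gauss valuations.
\end{proof}

\begin{notation}
Let $d$ be a positive multiple of $p$. Put
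\[
\cK_d:=\{k\in\cK:\ (p+1)d/p<k+1<(p+1)d\}.
\]
For $k\in\cK_d$ let $\ve_d(k)$ be the sign of the odd integer $k+1-2d$, and put $\ve_d(k):=0$ for other $k$. Define
\[
s_d(\kappa):=d-\frac dp+\sum_{k\in\cK_d}\ve_d(k)\,v(\kappa-k).
\]
For a pair $P$ and $k\in\cK$, put $\mu_d(k):=n_d-a_k$ if $k+1>2d$, and $\mu_d(k):=b_k-a_k-n_d$ otherwise. For integers $y\geq0$ put
\[
\Delta_\pm(y):=\sum_{\substack{i\geq1\\0<\pm(i-d)\leq y}}v(i),\qquad
\Lambda_\pm(y):=\sum_{\substack{k\in\cK_d\\0<\pm(k+1-2d)\leq y}}v(\kappa-k).
\]
We call $d$ \emph{good for $\kappa$} if $v(d)=1$ and, for all $y$,
\[
\Delta_\pm(y)\leq\lfloor 3y/10\rfloor,\qquad\Lambda_\pm(y)\leq\lfloor (y+5)/10\rfloor .
\]
\end{notation}

\begin{lemma}\label{good}
Let $\kappa\in\ZZ_p$ and let $R\geq1$ be an integer. There is an arithmetic progression of multiples of $p$, of difference $O(R)$, with the following property. If a member $d$ satisfies $0<d\leq p^R$ and $v(\kappa-k)\leq R$ for all $k\in\cK_d$, then $d$ is good for $\kappa$ and $s_d(\kappa)=d+O(R)$.
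\end{lemma}

\begin{proof}
Put $q_j:=(p-1)p^j$. The integers $k\equiv k_0\pmod{p-1}$ with $v(\kappa-k)\geq j$ form a class modulo $q_j$. Let $\beta_j'$ be the distance from $2d-1$ to this class, and $\beta_j$ the distance from $d$ to $p^j\ZZ$. Both are nondecreasing in $j$ and depend only on $d\bmod q_j$. Let $J\geq3$ be minimal with $p^{J-1}\geq1000R$. We choose $d\bmod q_J$ so that
\[
p\mid d,\quad\beta_1'\geq5,\quad\beta_2\geq10,\quad\beta_2'\geq25,\quad
\beta_j\geq p^{j-1}+10,\quad\beta_j'\geq q_{j-1}\quad(3\leq j\leq J).
\]
As $2d$ runs over the multiples of $2p$, we can arrange $\beta_1'\geq p(p-3)/2\geq5$. Of the $p$ lifts of $d$ from modulus $q_{j-1}$ to $q_j$, all but two have $\beta_j'\geq q_{j-1}+\beta_{j-1}'$. For $j\geq3$, all but two have $\beta_j\geq p^{j-1}+\beta_{j-1}$. For $j=2$, all but three have $\beta_2\geq2p$. So a lift remains, unless $p=5$ and $j=2$. In that case the two lifts excluded by $\beta_2'$ differ by $\pm10$ modulo $25$, so one of $d\equiv10,15\pmod{25}$ remains.

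Now count the contribution of each level $j$. A progression at distance $\geq\beta$ from the centre, with difference $\geq\beta$, has at most $y/\beta$ terms within distance $y$ on one side. The levels $J<j\leq R+1$ contribute at most $y/1000$ in all. The levels $j>R+1$ do not contribute to $\Lambda_\pm$, and for them the positive multiples of $p^j$ are at distance $\geq p^{j-1}$ from $d$. Hence
\begin{align*}
\Delta_\pm(y)&\leq\tfrac y5+\big\lfloor\tfrac{y+15}{25}\big\rfloor+\big(\tfrac1{35}+\tfrac1{100}+\tfrac1{1000}\big)y\,\one_{y\geq35}\leq\tfrac{3y}{10},\\
\Lambda_\pm(y)&\leq\big\lfloor\tfrac{y+15}{20}\big\rfloor+\big\lfloor\tfrac{y+75}{100}\big\rfloor+\big(\tfrac1{80}+\tfrac1{1000}\big)y\,\one_{y\geq100}\leq\tfrac{y+5}{10}.
\end{align*}
The left sides are integers, so $d$ is good.

The same count shows that the sum of $v(\kappa-k)$ over $k\in\cK$ in a subinterval of length $y$ of the range defining $\cK_d$ is $y/(p-1)^2+O(R)$. The two intervals in $s_d$ have lengths $(p-1)d$ and $(p-1)d/p$, which gives $s_d(\kappa)=d+O(R)$.
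\end{proof}

The following proposition is proved in \S\ref{s4}.

\begin{proposition}\label{support}
Let $P$ be a pair. Then $a_k(P)=\theta(P)\frac k{p+1}+O(1)$. If $d$ is good for $\kappa\in\cO_{\CC_p}$ and $s=s_d(\kappa)$, then:
\begin{enumerate}
\item[(a)] $C_P(\kappa,t)$ has at most $n_d$ slopes $<s$ and at least $n_d$ slopes $\leq s$;
\item[(b)] $F_P(\kappa,s)=h_d+\sum_{k\in\cK_d}\mu_d(k)v(\kappa-k)-n_ds$, with $h_d$ independent of $\kappa$;
\item[(c)] $\|(1-\tau p^{-s}U(\kappa))^{-1}\|\leq1$.
\end{enumerate}
\end{proposition}

As $\kappa$ approaches some $k\in\cK_d$, the number $s_d(\kappa)$ moves towards the Steinberg slope $k/2$, and $d$ stops being good long before it arrives. The next lemma shows that (a) and (b) persist all the way.

\begin{lemma}\label{extend}
Let $k\in\cK_d$ and $\ve:=\ve_d(k)$. Let $R_0$ be an integer with $p^{R_0-2}\geq2(p+1)d$, so that $s_d(k+x)=\sigma+\ve v(x)$ for $v(x)\geq R_0$, with $\sigma$ constant. Put $R_1:=\ve(k/2-\sigma)$. Suppose that $d$ is good for $k+p^{R_0+1}$, that $R_1>R_0+1$, and that $\sigma\leq k$. Then \textup{(a)} and \textup{(b)} hold for $\kappa=k+x$ whenever $R_0\leq v(x)<R_1$.
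\end{lemma}

\begin{proof}
Write $a=a_k(P)$, $b=b_k(P)$ and $t=\tau p^{-\sigma}x^{-\ve}$, and write $f\sim g$ if $v(f/g-1)>0$. On the annulus $R_0\leq v(x)\leq R_0+1$ the degree $d$ is good, so (a), (b) and (c) hold there. Formula (b) says that
\begin{equation}\label{wind}
F_P+as\quad(\text{if }\ve=1),\qquad F_P+(b-a)s\quad(\text{if }\ve=-1)
\end{equation}
is constant along $s=\sigma+\ve v(x)$. So it is enough to show that $x^aC_P(k+x,t)$, respectively $x^{a-b}C_P(k+x,t)$, is $\sim$ a constant for $R_0<v(x)<R_1$.

\emph{Step 1.} We find a compact operator $B(x)$ over $\LL$, analytic for $v(x)\geq R_0$, and a compact operator $B'$ with $\|B'\|\leq p^{-R_1}$, such that $M_0:=1-B(x)/x$ satisfies:
\begin{itemize}
\item $B(0)-B'$ has rank at most $a$;
\item $\|M_0^{-1}\|\leq1$ on the annulus;
\item the function above is $\sim$ a constant multiple of $x^a\det M_0$.
\end{itemize}
For $\ve=1$ take $B=\tau p^{-\sigma}U(k+x)$. By \eqref{entry} and \eqref{cl}, $U(k)$ is the sum of an operator of rank $a$ and one of norm $\leq p^{-k/2}$, as required.

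For $\ve=-1$, split $U$ into blocks according to degrees $\leq k$ (index $c$) and $>k$ (index $n$). Let $D=\diag(p^{j/2})_{j\leq k}$. For $v(x)\geq R_0-2$, the numbers $\binom{k+x}m$ with $m\leq2(k+1)$ are integral. By \eqref{entry}, $U_{cc}=DN(x)D$ with $\|N(x)\|\leq1$, and
\[
\|D^{-1}U_{cn}\|,\ \|U_{nc}D^{-1}\|\leq p^{-(k+1)/2},\qquad\|U_{nn}\|\leq p^{-(k+1)}.
\]
For $v(x)\geq R_0$ we get $N(x)\equiv N(0)\bmod p^2$ and $|t|\leq p^{k-1}$. Hence
\[
\tilde U:=U_{cc}+tU_{cn}(1-tU_{nn})^{-1}U_{nc}=D\tilde N D,\qquad\tilde N\equiv N(0)\bmod p^2.
\]
Now $N(0)$ is the matrix of \eqref{cl} from the basis given by the $z^j$ to that given by the $(pz)^i$. The map $\Tr$ preserves the lattice spanned by the first basis, and $W$ carries it onto the lattice spanned by the second. So $\|N(0)^{-1}\|\leq p$. It follows that $\tilde U^{-1}$ is analytic and $\det\tilde U\sim$ a constant. Take $B=\tau^{-1}p^\sigma\tilde U^{-1}$. The first property follows from \eqref{cl}, since $t=0$ at $x=0$. The second follows from (c), since $M_0^{-1}=1-(1-t\tilde U)^{-1}$ and $(1-t\tilde U)^{-1}$ is a block of $(1-tU)^{-1}$. The third follows from
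$C_P=\det(1-tU_{nn})\det(-t\tilde U)\det M_0$.

\emph{Step 2.} Put $M:=M_0+B'/x$. On the annulus $\|B'/x\|<1$, so $\det M\sim\det M_0$ and $\|M^{-1}\|\leq1$ there. Every $m\times m$ minor of $B(x)-B'$ vanishes to order $\geq m-a$ at $x=0$. Therefore $x^a\det M$ and the entries of $x^a(\det M)M^{-1}$ are analytic on the whole disc $v(x)\geq R_0$.

By \eqref{wind}, $x^a\det M$ has the same Gauss valuation at the radii $R_0$ and $R_0+1$. So its constant term dominates for $v(x)>R_0$. Thus $M^{-1}$ is analytic there, and the maximum principle gives $\|M^{-1}\|\leq1$ for all $v(x)\geq R_0+1$. As long as $v(x)<R_1$ we have $\|B'/x\|<1$, and so $x^a\det M_0\sim x^a\det M\sim$ a constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tech}]
Put $\ell:=\log s$, and let $R_0=O(\ell)$ be the least integer with $p^{R_0-2}\geq4(p+1)^2s$. Choose $k\in\cK\cap[s/2,2(p+1)s]$ with $R:=v(\kappa_0-k)\leq\infty$ maximal. Note that
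\begin{equation}\label{psi}
\psi:=\min\{s,k-s\}-\frac k{p+1}\leq\frac{p-1}{p+1}\,s,
\end{equation}
the maximum over $k$ being at $k=2s$. A constant $c_1$ will be fixed in Case 2.

\smallskip\noindent\textbf{Case 1:} $R\leq c_1\ell$. Lemma~\ref{good} gives $d<d'$ in $[s/2,2s]$, good for $\kappa_0$, with $s_d(\kappa_0)\leq s\leq s_{d'}(\kappa_0)$ and with $d'-d$ and $s_{d'}-s_d$ both $O(\ell)$. On the disc $v(\kappa-\kappa_0)\geq R+1$, the valuations $v(\kappa-k')$ for $k'\in\cK_d\cup\cK_{d'}$ are constant. By (b), $F_{P_1}(\kappa,s_d)$ is constant on this disc. By (a), the derivative of $F_{P_1}(\kappa,\cdot\,)$ on $(s_d,s_{d'})$ lies in $[-n_{d'},-n_d]$. So $F_{P_1}(\kappa,s)$ varies by $O(\ell^2)$. By Lemma~\ref{basic}, $F(\,\cdot\,,s)$ is constant on a disc $v(\kappa-\kappa_0)\geq O(\ell^2)$.

\smallskip\noindent\textbf{Case 2:} $R>c_1\ell$. Write $\kappa=k+x$ and $\kappa_0=k+x_0$. Apply Lemma~\ref{good} to $k+p^{R_0+1}$ with the bound $R_0+1$, and let $\mathcal D$ be the set of positive members $d\leq2(p+1)s$ of the progression. For $d\in\mathcal D$ and $v(x)\geq R_0$,
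\[
s_d(k+x)=\sigma_d+\ve_d(k)v(x),\qquad\sigma_d=d+O(\ell).
\]
As $d$ grows, $\ve_d(k)$ takes the values $0,1,-1,0$, changing at $\frac{k+1}{p+1}$, $\frac{k+1}2$ and $\frac{p(k+1)}{p+1}$. Thin out $\mathcal D$, keeping gaps $O(\ell)$, so that $\sigma_d+\ve_d(k)R_0$ is strictly increasing and Lemma~\ref{extend} applies whenever $\ve_d(k)\neq0$.

In the half-plane $\{(\rho,s'):\rho\geq R_0\}$ draw the lines $L_d:\ s'=\sigma_d+\ve_d(k)\rho$, stopping each slanted one where it meets $s'=k/2$. Properties (a) and (b) hold for $P_0$ and $P_1$ when $(v(x),s')\in L_d$, except perhaps at these end points. Together with the line $s'=k/2$, the $L_d$ bound regions of four kinds:
\begin{itemize}
\item horizontal strips;
\item trapezoids between two parallel slanted segments;
\item two unbounded wedges, each bounded by a horizontal $L_d$, the adjacent slanted one, and the line $s'=k/2$;
\item two triangles at $(R_0,k/2)$, in which $\rho=O(\ell)$.
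\end{itemize}
Fix $c_1$ so that $(R,s)$ lies to the right of the triangles. If it lies on a slanted segment, assign it to the region on the right. In a horizontal strip, the argument of Case 1 applies on the disc $v(x)\geq R_0$.

\emph{Trapezoids.} Let $L_d$ be the longer slanted side and $L_{d'}$ the shorter. Let $\Psi(\rho,s')$ be the affine function given by the right side of (b) for $P_1$ and $d$, with $v(x)=\rho$ and $s'$ arbitrary. By (a) and (b), $F_{P_1}(k+x,s)\leq\Psi(R,s)$ when $v(x)=R$. The difference $F_{P_1}-\Psi$ vanishes on $L_d$. By \eqref{wind} it is constant on $L_{d'}$, and evaluating at $\rho=R_0$ as in Case 1 shows that this constant is $O(\ell^2)$. By Lemma~\ref{basic}(2), $F_{P_1}\geq\Psi-O(\ell^2)$ on the closed trapezoid. So $F_{P_1}(\kappa,s)$ varies by $O(\ell^2)$ on the disc $v(\kappa-\kappa_0)\geq R+1$. In a trapezoid $R\leq\psi+O(\ell)$, so Lemma~\ref{basic} and \eqref{psi} give the result.

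\emph{Wedges.} Consider the lower wedge
\[
\sigma\leq s'\leq k/2,\qquad\rho\geq\max\{R_0,s'-\sigma'\},
\]
where $\sigma$ and $\sigma'$ are both $\frac k{p+1}+O(\ell)$. With $a$ as in Lemma~\ref{global}, put $\tilde F(x,s'):=F(k+x,s')+as'+\mathrm{const}$, normalized to vanish for $s'=\sigma$.

For $d=\frac k{p+1}+O(\ell)$, Proposition~\ref{support} gives $n_d(P_i)=a_k(P_i)+O(\ell)$. Hence (a) shows that $\tilde F=O(\ell^2)$ on the short vertical side of the wedge, and \eqref{wind} extends this to the slanted side. By Lemma~\ref{basic}(2),
\begin{equation}\label{low}
\tilde F(x,s')\geq-O(\ell^2)\quad\text{when $(v(x),s')$ lies in the wedge.}
\end{equation}
Apply (a) to $P_0$ on the line $s'=\sigma$, and to $P_1$ on the preceding horizontal line. This shows that $C(k+x,t)$ has at least $a-O(\ell)$ slopes $<\sigma$. So
\begin{equation}\label{up}
\tilde F(x,s')\leq O(\ell)(s'-\sigma)\quad\text{for }v(x)\geq R_0,\ s'\geq\sigma .
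\end{equation}

Put $e:=\ell+\min\{R,\ex(k)\}$. We claim that $\tilde F(x_0,s)\leq O(e\ell^2)$. By \eqref{up} we may assume $s-\sigma>c_2e\ell$ for a large constant $c_2$. Since $R\geq s-\sigma-O(\ell)$, we then have $R\geq c_2e\ell/2$ and $e=\ell+\ex(k)$. Let
\[
s^*:=\max\{\sigma,\tfrac{k+1}{p+1}+\ex(k)\}=\sigma+O(e),
\]
so that $s^*+1\leq s$. For $s'\in\{s^*,s^*+1\}$, the bound \eqref{low} holds on a disc $v(x)\geq O(e)$, and $\tilde F(0,s')\leq O(e\ell)$ by \eqref{up}. For $c_2$ large, Lemma~\ref{basic}(1) gives $\tilde F(x_0,s')=\tilde F(0,s')$. By Lemma~\ref{global}(2), $\tilde F(0,s^*+1)\leq\tilde F(0,s^*)$. Concavity in $s'$ now gives $\tilde F(x_0,s)\leq\tilde F(x_0,s^*)\leq O(e\ell)$, and the claim follows.

By the claim, \eqref{low} and Lemma~\ref{basic}(1), $F(\,\cdot\,,s)$ is constant on a disc $v(\kappa-\kappa_0)\geq\psi+O(e\ell^2)$. By \eqref{psi} this is enough. The upper wedge is handled by the same argument, with the direction of $s'$ reversed and $a$ replaced by $b-a$.
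\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Take $k\in\cK$ large, $s=\alpha=k/2$ and $x=(p-1)p^m$, and use the segments $L_d$ of Case 2. We have $m=\lfloor\frac k2-\frac k{p+1}-c\ell\rfloor$. Let $d<d'$ be the last two members of $\mathcal D$ whose segments rise and are still below $k/2$ at $\rho=m$. Then $d\geq\frac k{p+1}+c\ell-O(\ell)$, with implied constant independent of $c$. By (a), the number of slopes $<s_{d'}(k+x)$ of $C(k+x,t)$ is at least
\[
n_d(P_1)-n_{d'}(P_0)\geq a+(\theta(P_1)-\theta(P_0))\,c\ell-O(\ell).
\]
For large $c$ there are thus more than $a$ slopes $<k/2$. The falling segments show likewise that there are fewer than $b-a$ slopes $\leq k/2$. So $k/2$ has multiplicity $<b-2a$ in $C(k+x,t)$. By Lemma~\ref{global}(2) it has multiplicity $\geq b-2a$ in $C(k,t)$.
\end{proof}

\section{Proof of Proposition~\ref{support}}\label{s4}

Factor $U=\mathsf A\cG$, where
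\[
(\cG\phi)(g):=\sum_l\phi(gw_l^{-1})|w_l\Pi,\qquad\mathsf A\phi:=\phi\circ\iota .
\]
The target of $\cG$ is the space $\mathcal S_P'$ of $\phi$ with $\phi(g\gamma)=\phi(g)|\Pi^{-1}\gamma\Pi$. It has a basis $(g,i)$ defined as for $\mathcal S_P$. For $0\leq j\leq k\in\cK$, the index $(g,j)$ occurs for $\mathcal S_P$ exactly when $(g,k-j)$ occurs for $\mathcal S'_P$. The map $\mathsf A$ is an isometric isomorphism preserving degrees modulo $p^{1/2}$. So the two bases have equally many vectors in each degree, and we identify them by a degree-preserving bijection when taking determinants. The operator $\cG$ does not involve $\iota$ and is functorial in the projective module $P$.

Let $G$ be the matrix of $\cG$ in the bases given by the powers of $z$. Its entries lie in $\cR:=\cO\langle\kappa\rangle$. Fix a positive multiple $d$ of $p$, and use the block indices $0$ and $1$ for degrees $<d$ and $\geq d$.

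\subsection*{Zeros of minors}
Let $k\in\cK$. On the classical subspace, $\cG\phi=(\Tr\phi-\phi)|\Pi$. So on the columns of degree $\leq k$, the matrix $G(k)$ is the sum of a matrix of rank $a_k$ and a matrix supported at the positions $((g,k-j),(g,j))$. Given a square submatrix of size $n$, let $\pi$ be the number of its columns $(g,j)$ such that $j>k$ or $(g,k-j)$ is one of its rows. Its rank at $k$ is at most $a_k+\pi$, so
\begin{equation}\label{corank}
\text{its determinant vanishes at $k$ to order at least }n-a_k-\pi .
\end{equation}
For $G_{00}$ we have $\pi=0$ if $k+1>2d$, and $\pi=2n_d-b_k$ if $d\leq k+1<2d$. If $k+1<d$ then $\mu_d(k)\leq0$. So $\det G_{00}$ vanishes to order $\geq\mu_d(k)$ at every $k\in\cK$.

\subsection*{The principal minor}
Write $f^{[m]}:=f^m/m!$, $u:=z^p-z$ and $Z:=pz$. For $j=j_0+pj_1$ with $0\leq j_0<p$, put $e_j:=z^{j_0}u^{[j_1]}$. It has degree $j$ and the same $T$-character as $z^j$. Let $H$ be the matrix of $\cG$ from the vectors given by the $e_j$ to those given by the $Z^{[i]}$.

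\begin{lemma}\label{det}
The entries of $H$ lie in $\cR$, and:
\begin{enumerate}
\item $\det H_{00}$ is a unit of $\cR$ times $\prod_{k\in\cK_d}(\kappa-k)^{\mu_d(k)}$;
\item $\mu_d(k)=O(|(p+1)d-k-1|)$ for $k+1>2d$;
\item the entries of $H_{10}H_{00}^{-1}$ with row degree $d$ and column degree $d-1$ have Gauss valuation $\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the ring of $f\in\cR\langle z\rangle[1/p]$ all of whose derivatives map $\ZZ_p$ into $\cR$. Let $Y$ be the ring of series $\sum f_iZ^{[i]}$ with $f_i\in\cR$. By the chain rule, $X$ and $Y$ are $I$-stable, $e_j\in X$, and $X|w_l\Pi\subset Y$. So $H$ has entries in $\cR$.

By Taylor's formula, $I$ acts on $X/p$ through its reduction modulo $p$, that is, by scalars and affine substitutions. An affine substitution multiplies $u^{[m]}$ by a constant modulo $pX$. Hence the spaces $X_m:=\FF[z]_{<p}\,u^{[m]}$ are $I$-stable. They are independent over $\FF[\kappa]$, as one sees by taking the $m$-th derivative for the least $m$ present. On $Y/p$ the upper unipotent matrices act trivially, and $\mat10{pc}1$ sends $Z^{[i]}$ to $Z^{[i]}(1+cZ)^{\kappa-i}$. So the submodule $Y^i\subset Y/p$ of series of order $\geq i$ is $I$-stable. Thus $H_{00}\bmod p$ is the matrix of a map, functorial in $P$, from forms with values in $\bigoplus_{m<d/p}X_m[\kappa]$ to forms with values in $Y^0/Y^d$.

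Give $\kappa^nX_m$ the weight $n-m$, and $\kappa^nZ^{[i]}$ the weight $n-i$. Modulo $p$ and terms of lower weight,
\begin{equation}\label{top}
(q(z)u^{[m]})|w_l\Pi=(-1)^mq(0)\sum_{i\geq m}\binom im(l\kappa)^{i-m}Z^{[i]}.
\end{equation}
So $H_{ij}\bmod p$ has degree at most $i-\lfloor j/p\rfloor$ in $\kappa$.

Next we show that $\det H_{00}\not\equiv0\bmod p$. By functoriality we may take $P=\cO[\![K]\!]$, so that forms are functions on $K$. Suppose that $\sum_m\kappa^{n+m}q_m(g)(z)u^{[m]}$ is the part of top weight of a nonzero element of the kernel. It is $I$-equivariant. The $d$ vectors $\big(\binom iml^{i-m}\big)_{i<d}$, for $l\in\FF_p$ and $m<d/p$, are independent, being the Hasse derivatives at distinct points on polynomials of degree $<d$. By \eqref{top}, $q_m(g)(0)=0$ for all $g\in K$. Translating $g$ by upper unipotent matrices shows that $q_m(g)$ vanishes on $\FF_p$. So $q_m=0$ for all $m$, a contradiction.

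It follows that
\begin{equation}\label{count}
\sum_{k\in\cK}\max\{\mu_d(k),0\}\leq\deg(\det H_{00}\bmod p)\leq\sum_{(g,i),\ i<d}(i-\lfloor i/p\rfloor).
\end{equation}
For $P=\cO[\![K]\!]$ the right side is $(p^2-1)d^2/2p$, and
\[
\mu_d(k)=\min\{(p+1)d-(k+1),\ p(k+1)-(p+1)d\}.
\]
The positive part of this function of $k+1$ has corners at $(p+1)d/p$, $2d$ and $(p+1)d$, which are congruent modulo $p-1$. Its sum over a class modulo $p-1$ is therefore its integral divided by $p-1$, which is again $(p^2-1)d^2/2p$. So \eqref{count} is an equality for free modules.

In general, choose $P'$ with $P\oplus P'$ free. Since $\mu_d(k)$ and the right side of \eqref{count} are additive in $P$, equality must hold for $P$ and $P'$. Moreover, their values of $\mu_d(k)$ never have opposite signs. So $\mu_d(k)$ lies between $0$ and its value for $P\oplus P'$. This proves (1) and (2).

For (3), the coefficient of $Z^{[d]}$ in $Z^{[d-1]}(1+cZ)^{\kappa-d+1}$ is divisible by $d$. Hence $Y^{d-1}/Y^{d+1}$ is the direct sum of the $I$-stable lines spanned by $Z^{[d-1]}$ and $Z^{[d]}$. The reduction of the block in (3) is therefore functorial in $P$. For $P=\cO[\![K]\!]$ it is a $K$-map, over $\FF(\kappa)$, between the representations induced from the two corresponding characters of $I$. These characters are distinct. They are not Weyl conjugate, because $k_0$ is even and so $k_0\not\equiv2d-1\pmod{p-1}$. Thus the map is zero.
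\end{proof}

Taking $d=\frac k{p+1}+O(1)$ in Lemma~\ref{det}(2) gives the first assertion of Proposition~\ref{support}.

\subsection*{A block factorization}
Now let $d$ be good for $\kappa$ and $s=s_d(\kappa)$. Write
\[
G=\begin{pmatrix}1&0\\\mathsf L&1\end{pmatrix}\begin{pmatrix}G_{00}&0\\0&\mathsf S\end{pmatrix}\begin{pmatrix}1&\mathsf R\\0&1\end{pmatrix}.
\]

\begin{lemma}\label{norms}
In the orthonormal bases, at the point $\kappa$,
\[
\|\mathsf L\|\leq1,\qquad\|\mathsf R\|\leq p^{-1/2},\qquad\|p^{-s}\mathsf S\|\leq1,\qquad\|p^sG_{00}^{-1}\|\leq1.
\]
\end{lemma}

\begin{proof}
The entries are meromorphic functions on the closed unit disc with poles only in $\cK_d$. If such a function has Gauss valuation $\geq\gamma$ and order $\geq m_k$ at each $k\in\cK_d$, its valuation at $\kappa$ is at least $\gamma+\sum m_kv(\kappa-k)$. We bound the two terms in turn.

Put $r(i):=i-v(i!)$ and $r':=v((d/p)!)$. Since $v(d)=1$, we have $r(d)=r(d-1)$, $r'=v((d/p-1)!)$ and $r(d)+r'=d-d/p$. Also
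\[
G=\diag(p^i/i!)\,H\,\diag(\lfloor j/p\rfloor!)\,\mathsf E,
\]
where $\mathsf E$ is integral, upper triangular and unipotent. By Lemma~\ref{det}(1), $\det H_{00}$ has Gauss valuation $0$. So the $(i,j)$ entries of $\mathsf S$, $G_{00}^{-1}$, $\mathsf L$ and $\mathsf R$ have Gauss valuations at least
\[
r(i)+r',\qquad-r(j)-r',\qquad r(i)-r(j),\qquad0
\]
respectively. Passing from the powers of $z$ to those of $\zeta$ adds $(j-i)/2$.

Fix $k\in\cK_d$, so that $k\geq d$, and put $\ve=\ve_d(k)$. Each entry is, up to sign, a minor of $G$ divided by $\det G_{00}$. The minor is obtained from $G_{00}$ by adding a row and a column (for $\mathsf S$), deleting a row and a column (for $G_{00}^{-1}$), or replacing a row or a column (for $\mathsf L$ and $\mathsf R$). Adding a row or column of degree $i$ raises $\pi$ by at most $\one_{k-i<d}$, and deleting one lowers $\pi$ by $\one_{k-i<d}$. Adding or deleting a row and a column together raises $\pi$ by at most a further $\one_{i+j=k}$. Put
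\[
\eta(i):=\one_{0<k+1-2d\leq i-d}+\one_{0<2d-k-1\leq d-1-i}.
\]
Then $\one_{k-i<d}$ equals $\eta(i)$ if $\ve=1$, and $1-\eta(i)$ if $\ve=-1$. By \eqref{corank} and Lemma~\ref{det}(1), the orders at $k$ are at least
\[
\pm\ve-\eta(i)-\eta(j)-\one_{i+j=k}
\]
for $\mathsf S$ (upper sign) and $G_{00}^{-1}$ (lower sign), and at least $-\eta(i)-\eta(j)$ for $\mathsf L$ and $\mathsf R$.

Write the row degree as $d+y$ or $d-1-y$, and the column degree as $d+y'$ or $d-1-y'$, with $y,y'\geq0$. Adding the two estimates gives these lower bounds for the valuations at $\kappa$:
\[
\begin{array}{ll}
p^{-s}\mathsf S:&\frac{y+y'}2-\Delta_+(y)-\Lambda_+(y')-\Lambda_+(y+y'+1),\\[3pt]
p^sG_{00}^{-1}:&\frac{y+y'}2-\Delta_-(y')-\Lambda_-(y)-\Lambda_-(y+y'+1),\\[3pt]
\mathsf L:&\frac{y+y'-1}2-\Delta_+(y)-\Lambda_+(y)-\Delta_-(y')-\Lambda_-(y'),\\[3pt]
\mathsf R:&\frac{y+y'+1}2-\Lambda_-(y)-\Lambda_+(y').
\end{array}
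\]
We have $\Lambda_\pm(y)\leq y/5$, so the last bound is $\geq1/2$. The first two are $\geq0$ because $\lfloor\frac{3n}{10}\rfloor+\lfloor\frac{n+6}{10}\rfloor\leq\frac n2$ for $n=y+y'\geq0$. The third is $\geq0$ unless $y=y'=0$, because $\lfloor\frac{3n}{10}\rfloor+\lfloor\frac{n+5}{10}\rfloor\leq\frac{n-1}2$ for $n\geq1$. If $y=y'=0$, Lemma~\ref{det}(3) improves it from $-1/2$ to $1/2$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{support}]
Put $t=\tau p^{-s}$. Conjugation by the isometry $\mat1{\mathsf R}01$ turns $U$ into $\mathsf B\diag(G_{00},\mathsf S)$, where $\mathsf B=\mat1{\mathsf R}01\mathsf A\mat10{\mathsf L}1$. Then $1-tU$ becomes
\[
\mathsf Q\,\diag(tG_{00},1),\qquad\mathsf Q:=\diag((tG_{00})^{-1},1)-\mathsf B\diag(1,t\mathsf S).
\]
The operator $\mathsf Q-1$ is compact, and $\|\mathsf Q\|\leq1$ by Lemma~\ref{norms}. The reduction of $\mathsf B$ is block lower triangular, with invertible diagonal blocks $\bar{\mathsf A}_0$ and $\bar{\mathsf A}_1$. So $\det\mathsf Q$ reduces to
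\[
\det\big(\overline{(tG_{00})^{-1}}-\bar{\mathsf A}_0\big)\det\big(1-\bar{\mathsf A}_1\overline{t\mathsf S}\big)=q_0(\tau^{-1})\,q_1(\tau),
\]
where $q_0,q_1$ are polynomials with nonzero constant terms. As $C_P(\kappa,t)=t^{n_d}\det G_{00}\det\mathsf Q$, this proves (a), and with Lemma~\ref{det}(1) it proves (b). Since $\det\mathsf Q$ is a unit, $\|\mathsf Q^{-1}\|\leq1$. Together with $\|(tG_{00})^{-1}\|\leq1$ this gives (c).
\end{proof}

\section{Proof of Proposition~\ref{excess}}\label{s5}

Let $B$ be the Fargues--Fontaine ring of $\CC_p^\flat$ \cite{FF}. It carries the Galois-invariant valuations $v_r(\sum[x_n]p^n)=\inf(n+rv(x_n))$ for $r>0$, and $v_r(\varphi x)=v_{pr}(x)$. Let $B_J$ be its completion for the $v_r$ with $r$ in a compact interval $J$. Put $\xi=p-[p^\flat]$, so that the zero of $\varphi^n(\xi)$ lies at $r=p^{-n}$.

Let $h\geq1$, let $L/\QQ_p$ be finite, and let $a\in L$ with $v(a)>0$. Then
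\[
V_{h,a}:=\{x\in\xi^hB\otimes L:\ \varphi^2x-a\varphi x+p^hx=0\}
\]
is the irreducible two-dimensional crystalline representation with weights $0,h$ and Frobenius polynomial $X^2-aX+p^h$. For a nonordinary eigenform $f\in S_{h+1}(\Gamma_0(N))$ we have $\rho_f|_{\Gal_{\QQ_p}}\cong V_{h,a_p(f)}$. Moreover $V_{h,0}$ is, up to an unramified twist independent of $h$, induced from the $h$-th power of the Lubin--Tate character of $\QQ_{p^2}$; see \cite[\S3.1]{Br} and \cite[\S2.1]{CS}.

Results like the next lemma, modulo $p$ and with thresholds about $h/(p-1)$ and $h/p$, are in \cite{BLZ} and \cite{BL}.

\begin{lemma}\label{local}
There is a constant $c_0$, depending only on $p$, with the following property. If $0<M\leq v(a)-\frac h{p+1}-c_0$, then the traces of $V_{h,a}$ and $V_{h,0}$ are congruent modulo $p^M$.
\end{lemma}

\begin{proof}
Let $J=[1/p,1]$. The structure sheaf of the Fargues--Fontaine curve has $H^0=\QQ_p$ and $H^1=0$, which means that
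\[
0\to\QQ_p\to B_J\xrightarrow{\varphi^{-1}-1}B_{[1,1]}\to0
\]
is exact \cite[\S II.2]{FS}. Choose a continuous linear projection $\pi:B_J\to\QQ_p$. By the open mapping theorem there is a $c_0$ with
$\|w-\pi w\|\leq p^{c_0}\|(\varphi^{-1}-1)w\|$. The same inequality holds after tensoring with $L$.

Let $t_1$ be the Lubin--Tate period of $\QQ_{p^2}$. It satisfies $\varphi^2t_1=pt_1$ and has simple zeros exactly at the $\varphi^{2n}(\xi)$. So $r\mapsto v_r(t_1)$ is linear on $[1,p^2]$, its slope on $[p^{-2},1]$ is $p^2$ times as large, and the slope drops by $1$ at $r=1$. The slope on $[1,p^2]$ is therefore $1/(p^2-1)$, and
\begin{equation}\label{period}
v_1(t_1)-v_1(\varphi t_1)=-\frac1{p+1}.
\end{equation}

Put $t=t_1\varphi(t_1)$. Choose a $\ZZ_p$-basis $u_1,u_2$ of $W(\bar\FF_p)^{\varphi^2=-1}$ with $u_1\varphi u_2-u_2\varphi u_1=1$. The elements $y_i=u_it_1^h$ span a Galois-stable lattice of $V_{h,0}$, and we declare them orthonormal. For $x\in V_{h,a}$ put
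\[
w_i:=(x\,\varphi y_i-y_i\,\varphi x)/t^h .
\]
The numerator is divisible by $\xi^h$ and by $\varphi(\xi)^h$, so $w_i\in B_J\otimes L$. Direct calculation gives
\[
x=w_2y_1-w_1y_2,\qquad\varphi x=w_2\varphi y_1-w_1\varphi y_2,\qquad(\varphi^{-1}-1)w_i=a\,xy_i/t^h .
\]
The first two identities characterize $\mathbf w(x):=w_2\otimes y_1-w_1\otimes y_2$. Hence $\mathbf w:V_{h,a}\to B_J\otimes V_{h,0}$ is injective and Galois-equivariant. By \eqref{period}, $v_1(y_iy_j/t^h)\geq-h/(p+1)$. So the first and third identities give
\[
\|\mathbf w(x)-\pi\mathbf w(x)\|\leq p^{-M}\|\mathbf w(x)\|.
\]
Thus $\pi\mathbf w:V_{h,a}\to V_{h,0}$ is an isometry for the Galois-invariant norm $\|\mathbf w(x)\|$, and it commutes with the Galois action up to operators of norm $\leq p^{-M}$. Both spaces have dimension two, so the lemma follows.
\end{proof}

We use two further theorems.
\begin{enumerate}
\item[(i)] (\cite[Corollary 1.2.2]{Em}; see also \cite{Pan}.) A pro-modular representation whose reduction is absolutely irreducible on $\Gal_{\QQ_p}$, and which is de Rham at $p$ with weights $0$ and $h>0$, comes from a cuspidal eigenform of weight $h+1$.
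\item[(ii)] (\cite{CS}.) For $p>2$ and a fixed level prime to $p$, only finitely many non-CM eigenforms of even weight have $a_p=0$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{excess}]
It suffices to treat each class $h=k+1\equiv h_0\pmod{p(p^2-1)}$ separately. Since $\ex(k)$ is finite, we may also discard finitely many $k$, at the cost of multiplying $\Phi$ by a power of $p$.

By the description of $V_{h,0}$ as an induction, the trace of $g\in\Gal_{\QQ_p}$ on it equals $T_g(h-h_0)$ for a series $T_g\in\ZZ_p[\![y]\!]$. Let $\mathbb T$ be the big Hecke algebra of the cusp forms of level $\Gamma_0(N)$ and all weights, localized at $\bar r$. It is a complete Noetherian local ring carrying the trace $\mathrm{tr}$ of the Galois representations. Put
\[
\mathcal T:=\mathbb T[\![y]\!]\big/\big(\mathrm{tr}(g)-T_g(y):g\in\Gal_{\QQ_p}\big),\qquad y_k:=k+1-h_0 .
\]
This is a variant of the ring of locally induced deformations in \cite{CS}. If $\ex(k)>c_0$, Lemma~\ref{local} gives a homomorphism
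\begin{equation}\label{hom}
\mathcal T/(y-y_k)\longrightarrow\bar\ZZ_p/p^{\ex(k)-c_0}.
\end{equation}
Since $h$ is odd, $p+1\nmid h$, and the reduction of $V_{h,0}$ is absolutely irreducible. If it differs from $\bar r|_{\Gal_{\QQ_p}}$, then $\mathcal T=0$ and $\ex(k)\leq c_0$. This covers the locally reducible case.

Assume that they agree. We claim that $y-y_k$ is a unit of $\mathcal T[1/p]$ for all but finitely many $k$. If it is not a unit, then $\mathcal T/(y-y_k)$ has a $\bar\QQ_p$-point. This is a pro-modular lift of $\bar r$, unramified outside $Np$, which restricts to $V_{k+1,0}$ at $p$. By (i) it comes from a newform of weight $k+2$ and level prime to $p$ with $a_p=0$. Its level divides $N^3$, because its Swan conductors are those of $\bar r$. By (ii), for all but finitely many $k$ this form has CM. As it is not ordinary, $p$ is inert in the CM field. This contradicts the hypothesis on $\bar r$ and proves the claim.

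Let $\mathfrak q$ be a minimal prime of $\mathcal T$. If $p\in\mathfrak q$, put $\Phi_{\mathfrak q}:=p$. Otherwise, by Cohen's structure theorem, $\mathcal T/\mathfrak q$ is finite over a subring $\cO[\![X_1,\dots,X_n]\!]$. Let $Q(Y)$ be the minimal polynomial of $y$ over this subring, and let $\Phi_{\mathfrak q}\in\cO[Y]$ be the monic polynomial obtained by setting all $X_i=0$. For $k$ as in the claim, taking norms shows that $Q(y_k)$ is a unit of $\cO[\![X_1,\dots,X_n]\!][1/p]$. So it is a power of $p$ times a unit, and hence a unit multiple of $\Phi_{\mathfrak q}(y_k)$. In both cases $\Phi_{\mathfrak q}(y_k)\in\mathfrak q+(y-y_k)$.

A fixed power of the product of the minimal primes is zero. The same power $\Phi_0$ of $\prod_{\mathfrak q}\Phi_{\mathfrak q}$ then satisfies $\Phi_0(y_k)\in(y-y_k)\mathcal T$. By \eqref{hom}, $\ex(k)\leq c_0+v(\Phi_0(y_k))$, which proves the proposition.
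\end{proof}

\begin{thebibliography}{LTXZ-2}

\bibitem[BC]{BC} K. Buzzard and F. Calegari, A counterexample to the Gouv\^ea--Mazur conjecture, {\it C. R. Acad. Sci. Paris} {\bf 338} (2004), 751--753.

\bibitem[BL]{BL} J. Bergdall and B. Levin, Reductions of some two-dimensional crystalline representations via Kisin modules, {\it Int. Math. Res. Not.} (2022).

\bibitem[BLZ]{BLZ} L. Berger, H. Li and H. J. Zhu, Construction of some families of 2-dimensional crystalline representations, {\it Math. Ann.} {\bf 329} (2004), 365--377.

\bibitem[BP]{BP} J. Bergdall and R. Pollack, Slopes of modular forms and the ghost conjecture II, {\it Trans. Amer. Math. Soc.} {\bf 372} (2019), 357--388.

\bibitem[Br]{Br} C. Breuil, Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\QQ_p)$ II, {\it J. Inst. Math. Jussieu} {\bf 2} (2003), 23--58.

\bibitem[Co]{Co} R. Coleman, $p$-adic Banach spaces and families of modular forms, {\it Invent. Math.} {\bf 127} (1997), 417--479.

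\bibitem[CS]{CS} F. Calegari and N. Talebizadeh Sardari, Vanishing Fourier coefficients of Hecke eigenforms, {\it Math. Ann.} {\bf 381} (2021); arXiv:2003.07570.

\bibitem[Em]{Em} M. Emerton, Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\QQ}$, preprint, 2011.

\bibitem[FF]{FF} L. Fargues and J.-M. Fontaine, Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique, {\it Ast\'erisque} {\bf 406} (2018).

\bibitem[FS]{FS} L. Fargues and P. Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.

\bibitem[GM]{GM} F. Gouv\^ea and B. Mazur, Families of modular eigenforms, {\it Math. Comp.} {\bf 58} (1992), 793--805.

\bibitem[GN]{GN} T. Gee and J. Newton, Patching and the completed homology of locally symmetric spaces, {\it J. Inst. Math. Jussieu} {\bf 21} (2022), 395--458.

\bibitem[Go]{Go} F. Gouv\^ea, Where the slopes are, {\it J. Ramanujan Math. Soc.} {\bf 16} (2001), 75--99.

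\bibitem[LTXZ-1]{L1} R. Liu, N. Truong, L. Xiao and B. Zhao, A local analogue of the ghost conjecture of Bergdall--Pollack, {\it Peking Math. J.} {\bf 7} (2024), 247--344.

\bibitem[LTXZ-2]{L2} R. Liu, N. Truong, L. Xiao and B. Zhao, Slopes of modular forms and geometry of eigencurves, arXiv:2302.07697.

\bibitem[LWX]{LWX} R. Liu, D. Wan and L. Xiao, The eigencurve over the boundary of weight space, {\it Duke Math. J.} {\bf 166} (2017), 1739--1787.

\bibitem[Pan]{Pan} L. Pan, On locally analytic vectors of the completed cohomology of modular curves II, arXiv:2209.06366.

\bibitem[Ren]{Ren} R. Ren, The localized Gouv\^ea--Mazur conjecture, arXiv:2206.11577.

\bibitem[Wan]{Wan} D. Wan, Dimension variation of classical and $p$-adic modular forms, {\it Invent. Math.} {\bf 133} (1998), 449--463.

\bibitem[Wang]{Wang} L. Wang, The local and global ghost theorems in the non-generic case, arXiv:2609.16714.

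\end{thebibliography}
\end{document}
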